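\documentclass[aps,prx,onecolumn,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\Wick}{\mathrm{Wick}}
\newcommand{\Lmax}{\lambda_{\max}}
\newcommand{\Lsep}{\lambda_{\mathrm{sep}}}
\newcommand{\tn}[1]{{|\!|\!|#1|\!|\!|}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}

\begin{document}
\title{Approximating quantum many-body energies within a logarithmic factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study approximations to the largest eigenvalue $\Lmax$ of a traceless Hamiltonian with two-body interactions.
First, we consider $n$ fermionic modes with arbitrary quadratic and quartic couplings.
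We give a polynomial-time classical algorithm that estimates $\Lmax$ within a factor $O(\log n)$ and describes an efficiently preparable state of energy at least $\Lmax/O(\log n)$.
The best previous factor was $O(\sqrt n)$. Ours matches the best one known for classical binary quadratic functions, which are a special case.
Secondly, we show that Gaussian states approximate the operator norm of any quartic Hamiltonian within a factor $O(\sqrt n)$, which is optimal.
Both results rest on an approximate Wick theorem that holds for every fermionic state.
Finally, we prove that every traceless $2$-local qubit Hamiltonian has a product state of energy at least $\Lmax/3.82$.
This improves Lieb's bound $\Lmax/9$, and no bound better than $\Lmax/3$ is possible.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Finding the extremal energy of interacting fermions or spins is a basic task in chemistry and condensed matter physics. At inverse-polynomial precision it is QMA-hard~\cite{KKR,LCV}, so it is natural to ask what fraction of the optimal energy an efficient algorithm can guarantee.

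The classical benchmark is the maximization of
\begin{equation}
\sum_{a<b} B_{ab}\,x_ax_b, \qquad x\in\{\pm1\}^n .
\label{eq:qp}
\end{equation}
Building on the semidefinite programming (SDP) method of Goemans and Williamson~\cite{GW}, Charikar and Wirth~\cite{CW} approximated this maximum within a factor $O(\log n)$. To our knowledge this has not been improved. Arora et al.~\cite{Arora} showed that a factor $O(\log^{\eta}n)$ is quasi-NP hard to achieve, for some constant $\eta>0$.

Bravyi, Gosset, K\"onig, and Temme~\cite{BGKT} studied two quantum versions of Eq.~\eqref{eq:qp}. For traceless $2$-local qubit Hamiltonians they matched the factor $O(\log n)$ using product states. For traceless fermionic Hamiltonians with quadratic and quartic terms they obtained only $O(n\log n)$, using Gaussian states. They conjectured that Gaussian states always capture a constant fraction of the optimum, which would have given $O(\log n)$ for fermions too. The conjecture is false: Gaussian states lose a factor $\Omega(\sqrt n)$ on the Sachdev-Ye-Kitaev (SYK) model~\cite{HTS,HO}. Constant factors have since been obtained for special families, including sparse Hamiltonians~\cite{HSHT}, certain models with density-density interactions~\cite{STH,DFS} and, by quantum algorithms, the SYK model itself~\cite{HO,BCD}. For general fermionic Hamiltonians the best known factor is $O(\sqrt n)$, due to Parekh~\cite{Parekh}.

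Here we show that the factor $O(\log n)$ is attainable for fermions after all. This result and a consequence for Gaussian states are presented in Section~\ref{sec:fermion}. In Section~\ref{sec:qubit} we turn to qubits and to another question raised in Ref.~\cite{BGKT}, the best constant in Lieb's theorem on product states.

\section{Many-body fermionic problems}
\label{sec:fermion}

Consider $n\ge2$ fermi modes, represented on $n$ qubits by the Jordan-Wigner transformation, and put $N=2n$. The Majorana operators $c_1,\ldots,c_N$ are hermitian and satisfy $c_pc_q+c_qc_p=2\delta_{pq}I$. We study Hamiltonians
\begin{equation}
h=h_1+h_2,\qquad h_1=i\sum_{p,q=1}^N V_{pq}\,c_pc_q,\qquad h_2=-\sum_{p,q,r,s=1}^N W_{pqrs}\,c_pc_qc_rc_s ,
\label{eq:h}
\end{equation}
where $V$ and $W$ are arbitrary real, fully antisymmetric tensors. The minus sign is only a convention. Our main result is the following.

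\begin{theorem}
\label{thm:main}
There are polynomial-time classical algorithms that take a Hamiltonian $h$ of the form Eq.~\eqref{eq:h} and do the following.
\begin{enumerate}
\item[(a)] Deterministically compute a number $\Lambda$ such that $\Lambda/O(\log n)\le\Lmax(h)\le\Lambda$.
\item[(b)] With probability at least $2/3$, output a description of a state $\rho$ such that
\[
\tr(\rho h)\ge\frac{\Lmax(h)}{O(\log n)} .
\]
For each fixed $k$, this energy can be computed classically in polynomial time with relative error $O(\log^{-k}n)$.
\item[(c)] For any fixed $\epsilon>0$, with probability at least $2/3$, output a description of a state $\rho$ such that $\tr(\rho h)\ge\Lmax(h)/O(n^{\epsilon})$. For each fixed $k$, this energy can be computed classically in polynomial time with relative error $O(n^{-k})$.
\end{enumerate}
The description in (b) and (c) yields a polynomial-size quantum circuit that prepares $\rho$ to any inverse-polynomial accuracy.
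\end{theorem}

The closest earlier result is Parekh's algorithm~\cite{Parekh}. It returns a Gaussian state or a sparse superposition of basis states, whose energy is at least $\Lmax(h)/O(\sqrt n)$ and can be evaluated classically. Parts (a) and (b) lower the factor from $\sqrt n$ to $\log n$. Part (c) lowers it to $n^\epsilon$ while retaining classical evaluation of the energy at inverse-polynomial precision. Our states are specified by circuits rather than by lists of amplitudes, and we have not tried to optimize the hidden constants, which are large.

There is little room for further improvement. Replacing $x_a$ by $-ic_{2a-1}c_{2a}$ turns Eq.~\eqref{eq:qp} into a Hamiltonian of the form Eq.~\eqref{eq:h}. A factor $o(\log n)$ in part (a) would therefore improve on Ref.~\cite{CW}, and a factor $O(\log^\eta n)$ is quasi-NP hard.

To prove the theorem we split the quartic correlations of an arbitrary state into two parts. Each part lies in a convex set described by an SDP, and each SDP can be rounded at a logarithmic cost.

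We need some notation. Write $\la S,S'\ra$ for the sum of entrywise products of two tensors, $\|S\|_2$ for the Euclidean norm, and $\|\cdot\|$ for the operator norm. Let $\wedge^m$ be the space of real antisymmetric tensors in $(\RR^N)^{\otimes m}$. A tensor with four indices is also viewed as an operator on $\RR^N\otimes\RR^N$, with row index $pq$ and column index $rs$. Dividing the indices of a tensor $S$ into two nonempty groups turns it into a matrix, called a \emph{flattening}. Define
\[
\tn{S}=\max\{\|M\| \,:\, M \text{ is a flattening of } S\}.
\]
This norm satisfies $\tn{S}\le\|S\|_2$. It is invariant under permutations of the index positions, so antisymmetrization cannot increase it.

For a state $\rho$, let $T(\rho)\in\wedge^4$ have entries $-\tr(\rho\,c_pc_qc_rc_s)$ for pairwise distinct $p,q,r,s$. Then $\tr(\rho h_2)=\la W,T(\rho)\ra$. For a real operator $\Gamma\ge0$ supported on $\wedge^2$, define
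\[
\Wick(\Gamma)_{pqrs}=\Gamma_{pqrs}-\Gamma_{prqs}+\Gamma_{psqr},\qquad \nu(\Gamma)=\|\tr_2\Gamma\| ,
\]
where $\tr_2$ is the partial trace over the second factor. Then $\Wick(\Gamma)\in\wedge^4$ and $\la W,\Wick(\Gamma)\ra=3\la W,\Gamma\ra$. If $\Gamma=\sum_a|A_a\ra\la A_a|$ with antisymmetric matrices $A_a$, then
\[
\tr_2\Gamma=\sum_aA_aA_a^T=\sum_aA_a^TA_a .
\]
Every $X\in\wedge^2$ with $\|X\|\le1$ is the covariance matrix of a mixed Gaussian state. By Wick's theorem this state has $T=\Wick(|X\ra\la X|)$, see Appendix~F of Ref.~\cite{BGKT}. We show that every state obeys a similar formula, up to an error whose flattenings are bounded independently of $n$.

\begin{theorem}[\bf Approximate Wick theorem]
\label{thm:wick}
For every state $\rho$ of $n$ fermi modes there are an operator $\Gamma\ge0$ supported on $\wedge^2$ and a tensor $R\in\wedge^4$ such that
\[
T(\rho)=\Wick(\Gamma)+R,\qquad \nu(\Gamma)\le15,\qquad \tn{R}\le60 .
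\]
\end{theorem}

Parekh~\cite{Parekh} proved a related statement by a different method. In our notation, $T(\rho)$ is within $O(1)$ in operator norm, and within $O(\sqrt n)$ in Euclidean norm, of the corresponding tensor for a mixture of Gaussian states. What matters for us is simultaneous control of the $N^2\times N^2$ and the $N\times N^3$ flattenings. We shall see that \emph{every} tensor obeying both bounds can be rounded to a state.

Define
\begin{align}
\gamma&=\max\{\la W,\Wick(\Gamma)\ra \,:\, \Gamma\ge0 \text{ supported on } \wedge^2,\ \tr_2\Gamma\le I\},\label{eq:gamma}\\
\kappa&=\max\{\la W,R\ra \,:\, R\in\wedge^4,\ \tn{R}\le1\}.\label{eq:kappa}
\end{align}
Both are SDPs of polynomial size, since a bound on an operator norm is a linear matrix inequality. The first is the relaxation used in Ref.~\cite{BGKT}. Taking $R$ proportional to $W$ shows that $\kappa\ge\|W\|_2$. Theorem~\ref{thm:wick} gives
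\begin{equation}
\Lmax(h_2)\le15\gamma+60\kappa .
\label{eq:upper}
\end{equation}

Three lemmas complete the algorithm. The first removes the quadratic term. It adapts Lemma~6 of Ref.~\cite{BGKT} to states given by circuits and is proved in Appendix~\ref{app:reversal}.

\begin{lemma}
\label{lem:reversal}
Let $Z=-ic_{N+1}c_{N+2}$, and let $h'=h_1Z+h_2$, a quartic Hamiltonian on $n+1$ modes. Then $\Lmax(h')=\Lmax(h)$. A circuit preparing a state $\rho'$ can be efficiently converted into one preparing an $n$-mode state $\rho$ with $\tr(\rho h)=\frac12\tr(\rho'h')$.
\end{lemma}

The second lemma rounds Eq.~\eqref{eq:gamma}. The method is due to So~\cite{So} and was applied to fermions in Ref.~\cite{BGKT}. Appendix~\ref{app:gauss} contains a short proof.

\begin{lemma}
\label{lem:gauss}
Suppose $\gamma\ge\kappa$. There is a polynomial-time algorithm that, with probability at least $2/3$, outputs a mixed Gaussian state $\rho$ with $\tr(\rho h_2)\ge\gamma/O(\log n)$.
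\end{lemma}

To round Eq.~\eqref{eq:kappa} we add $2n$ ancillary modes, so that there are Majorana operators $c_1,\ldots,c_{3N}$. The operators
\[
f_p=\frac{c_p+c_{N+p}}{\sqrt2},\qquad g_p=\frac{c_p-c_{N+p}}{\sqrt2},\qquad d_p=c_{2N+p},\qquad 1\le p\le N,
\]
again obey the Majorana relations. Given $R\in\wedge^4$ and a real $\theta$, define
\begin{equation}
\rho_0=2^{-3n}\prod_{p=1}^N(I+if_pd_p),\qquad
K=\sum_{p,q,r,s=1}^NR_{pqrs}\,d_pg_qg_rg_s,\qquad
\rho_\theta=e^{-i\theta K}\rho_0\,e^{i\theta K}.
\label{eq:state}
\end{equation}
This construction is modeled on the variational state of Hastings and O'Donnell~\cite{HO} for the SYK model. Their generator is built from the random couplings of the Hamiltonian, and their analysis uses that randomness. Our generator is built from an SDP solution, and the analysis uses only the bound on $\tn{R}$.

\begin{lemma}
\label{lem:state}
There is an explicit $\theta_0=\Theta(1/\log n)$ with the following property. Let $\tn{R}\le1$, $0\le\theta\le\theta_0$, and $E(\theta)=\tr(\rho_\theta h_2)$. Then
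\begin{equation}
|E(\theta)-12\,\theta\la W,R\ra|\le\kappa\theta .
\label{eq:linear}
\end{equation}
For each fixed $k\ge1$, the degree-$k$ Taylor polynomial of $E$ at zero can be computed in polynomial time, and it differs from $E(\theta)$ by $O(\kappa\theta^{k+1})$ uniformly in $n$.
\end{lemma}

The proof is given in Appendix~\ref{app:state}. The error in Eq.~\eqref{eq:linear} is measured by $\kappa$ and not by $\|h_2\|$. This is essential, because $\|h_2\|$ can exceed $\Lmax(h_2)$ by a factor of order $n$.

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:reversal} we may assume that $h=h_2\ne0$. We treat SDP solutions as exact. Since $\kappa\ge\|W\|_2$, it is enough to find feasible solutions whose additive error is a small constant times $\|W\|_2$, which takes polynomial time and affects only constant factors. The algorithm is as follows.
\begin{center}
\fbox{\parbox{0.8\linewidth}{
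\begin{algorithmic}
\State Solve Eqs.~(\ref{eq:gamma},\ref{eq:kappa}), and let $R$ be an optimal solution of Eq.~\eqref{eq:kappa}
\State $\Lambda\gets15\gamma+60\kappa$
\If{$\gamma\ge\kappa$}
\State $\rho\gets$ the Gaussian state of Lemma~\ref{lem:gauss}
\Else
\State $\rho\gets$ the reduced state of $\rho_{\theta}$ on the first $n$ modes, with $\theta=\theta_0$
\EndIf
\State \Return $\Lambda$ and $\rho$
\end{algorithmic}}}
\end{center}
In the first case the energy is at least $\gamma/O(\log n)$ with probability at least $2/3$. In the second case it is at least $11\kappa\theta_0$, by Eq.~\eqref{eq:linear}. Since $\Lambda\le75\max\{\gamma,\kappa\}$, in either case we obtain a state of energy at least $\Lambda/O(\log n)$. Together with Eq.~\eqref{eq:upper} this proves (a) and the energy bound in (b). For (c), use $\theta=\min\{\theta_0,n^{-\epsilon}\}$ instead.

The energy of a Gaussian state is given exactly by Wick's theorem. The energy of $\rho_\theta$ is at least $11\kappa\theta$, so Lemma~\ref{lem:state} computes it with relative error $O(\theta^j)$ for any fixed $j$. Take $j=k$ in (b) and $j=\lceil k/\epsilon\rceil$ in (c).

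Finally, Gaussian states such as $\rho_0$ have polynomial-size preparation circuits. The operator $K$ is a sum of $O(n^4)$ Pauli operators with bounded coefficients, so $e^{-i\theta K}$ can be implemented by a product formula~\cite{Lloyd}.
\end{proof}

It remains to prove Theorem~\ref{thm:wick}. We use only two properties of $T=T(\rho)$. They are Majorana forms of standard positivity conditions on two-particle density matrices~\cite{Erdahl}. The second relies on the vanishing of the degree-six part of the square of a cubic operator, a fact also exploited in Refs.~\cite{HO,Christiansen}.

\begin{lemma}
\label{lem:positivity}
We have $T\ge-2I$. For every unit vector $v\in\RR^N$ and every $t\in\wedge^3$,
\begin{equation}
\la T,v\otimes t\ra^2\le6\|t\|_2^2+9\la t|I\otimes T|t\ra .
\label{eq:cubic}
\end{equation}
\end{lemma}
\begin{proof}
For $A\in\wedge^2$ consider the hermitian operators
\[
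\hat v=\sum_p v_pc_p,\qquad \hat A=i\sum_{p,q} A_{pq}c_pc_q,\qquad \hat t=i\sum_{q,r,s} t_{qrs}c_qc_rc_s .
\]
Two different quadratic monomials commute only if they are disjoint. Two different cubic monomials commute only if they share exactly one index. Anticommuting pairs cancel in a square, so
\[
\tr(\rho\hat A^2)=2\|A\|_2^2+\la A|T|A\ra,\qquad
\tr(\rho\,\hat t^{\,2})=6\|t\|_2^2+9\la t|I\otimes T|t\ra .
\]
Here $9$ counts the possible positions of the shared index. The first identity gives $T\ge-2I$. Next, $c_p$ commutes with a cubic monomial that contains it and anticommutes with all others. Hence $\frac i2\tr(\rho[\hat v,\hat t\,])=\la T,v\otimes t\ra$. Since $\hat v^2=I$, the Cauchy-Schwarz inequality gives Eq.~\eqref{eq:cubic}.
\end{proof}

Let $\pi$ be the cyclic shift of the three factors of $(\RR^N)^{\otimes3}$.

\begin{lemma}
\label{lem:cross}
If $\Gamma,F\ge0$ are supported on $\wedge^2$ and $j\in\{1,2\}$, then
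\[
\|(I\otimes\Gamma^{1/2})\,\pi^j\,(I\otimes F^{1/2})\|^2\le\nu(\Gamma)\,\nu(F).
\]
\end{lemma}
\begin{proof}
Both $\Gamma$ and $F$ commute with the swap of their two factors. After permuting factors it therefore suffices to bound $(I\otimes\Gamma^{1/2})(F^{1/2}\otimes I)$. Write $\Gamma=\sum_a|A_a\ra\la A_a|$ and $F=\sum_b|B_b\ra\la B_b|$. This operator has the same norm as the block matrix with blocks $(I\otimes\la A_a|)(|B_b\ra\otimes I)=B_bA_a$. For any vectors $y_b\in\RR^N$,
\[
\sum_a\Big\|\sum_bB_bA_ay_b\Big\|_2^2\le\Big\|\sum_bB_bB_b^T\Big\|\sum_{a,b}\|A_ay_b\|_2^2\le\nu(F)\,\nu(\Gamma)\sum_b\|y_b\|_2^2 .\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:wick}]
We take $\Gamma$ to be the part of the spectrum of $T$ above a threshold $L\ge30$. Let $\phi(\lambda)=1-L/\lambda$ for $\lambda>L$, and $\phi(\lambda)=0$ otherwise. Define
\[
F=\phi(T),\qquad \Gamma=TF,\qquad x=\nu(\Gamma),\qquad G=I\otimes\Gamma^{1/2}.
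\]
The operators $F$ and $\Gamma$ commute and are supported on $\wedge^2$. Checking each eigenvalue of $T$ shows that
\begin{equation}
0\le F\le I,\qquad F\le\Gamma/L,\qquad -2I\le T-\Gamma\le LI,\qquad \|\Gamma^{1/2}(I-F)\|^2\le L/4 .
\label{eq:spectral}
\end{equation}
Thus Eq.~\eqref{eq:cubic} implies, for unit $v$ and $t\in\wedge^3$,
\begin{equation}
\la T,v\otimes t\ra^2\le(6+9L)\|t\|_2^2+9\|Gt\|_2^2 .
\label{eq:cubic2}
\end{equation}
Since $\nu(F)\le x/L$, Lemma~\ref{lem:cross} implies, for every $w\in(\RR^N)^{\otimes3}$,
\begin{equation}
\|G(\pi+\pi^2)(I\otimes F)w\|_2\le\frac{2x}{\sqrt L}\,\|(I\otimes F^{1/2})w\|_2 .
\label{eq:cross2}
\end{equation}
Put $\Sigma=I+\pi+\pi^2$, and let $P$ be the orthogonal projector onto $\wedge^3$. For $u\in\RR^N\otimes\wedge^2$ we have
\begin{equation}
\Sigma u=3Pu,\qquad \la T,v\otimes\Sigma u\ra=3\la T,v\otimes u\ra .
\label{eq:sym}
\end{equation}

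First we bound $x$. Choose a unit vector $v$ with $\la v|\tr_2\Gamma|v\ra=x$, and let $w_{qrs}=v_r\delta_{qs}$. Then $\la w|I\otimes Q|w\ra=\la v|\tr_2Q|v\ra$ for every operator $Q$. Set $u=(I\otimes F)w$ and $t=\Sigma u$. By Eq.~\eqref{eq:spectral},
\[
\|u\|_2^2\le\|(I\otimes F^{1/2})w\|_2^2\le x/L,\qquad \|Gu\|_2^2\le x,\qquad
\la T,v\otimes u\ra=\la v|\tr_2(TF)|v\ra=x .
\]
Eqs.~(\ref{eq:cross2},\ref{eq:sym}) now give
\[
\la T,v\otimes t\ra=3x,\qquad \|t\|_2^2\le9x/L,\qquad \|Gt\|_2\le\sqrt x\,(1+2x/L).
\]
Substituting into Eq.~\eqref{eq:cubic2}, we find that either $x=0$ or
\[
x\le9+6/L+(1+2x/L)^2 .
\]
For $x=15$ and $L\ge30$ the right-hand side is at most $13.2$. Hence $x\ne15$ for every $L\ge30$. But $x$ depends continuously on $L$ and vanishes for $L\ge\|T\|$. Therefore $x<15$ for all $L\ge30$.

Now fix $L=30$ and let $R=T-\Wick(\Gamma)$. Since $R$ is antisymmetric, there are only two flattenings to bound. Write $\Gamma=\sum_a|A_a\ra\la A_a|$. As operators, the second and third terms of $\Wick(\Gamma)$ equal $\sum_aA_a\otimes A_a$, up to a sign or a swap. By the Cauchy-Schwarz inequality,
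\[
\Big\|\sum_aA_a\otimes A_a\Big\|\le\Big\|\sum_aA_aA_a^T\Big\|^{1/2}\Big\|\sum_aA_a^TA_a\Big\|^{1/2}=x .
\]
So the $N^2\times N^2$ flattening has norm at most $\|T-\Gamma\|+2x\le60$.

The norm of the $N\times N^3$ flattening is the maximum of $\la R,v\otimes t\ra$ over unit vectors $v\in\RR^N$ and $t\in\wedge^3$. By the antisymmetry of $t$,
\[
\la\Wick(\Gamma),v\otimes t\ra=3\la\Gamma,v\otimes t\ra=3\la T,v\otimes(I\otimes F)t\ra .
\]
Using Eq.~\eqref{eq:sym} we get
\[
\la R,v\otimes t\ra=\la T,v\otimes t'\ra,\qquad t'=t-\Sigma(I\otimes F)t\in\wedge^3 .
\]
Since $t'=(I-3P(I\otimes F)P)t$, we have $\|t'\|_2\le2$. Eqs.~(\ref{eq:spectral},\ref{eq:cross2}) give
\[
\|Gt'\|_2\le\|G(I\otimes(I-F))t\|_2+\|G(\pi+\pi^2)(I\otimes F)t\|_2\le\frac{\sqrt L}{2}+\frac{2x}{\sqrt L}\le\frac32\sqrt{30}.
\]
Applying Eq.~\eqref{eq:cubic2} to $t'$ yields $\la R,v\otimes t\ra^2\le276\cdot4+9\cdot67.5<60^2$.
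\end{proof}

Theorem~\ref{thm:wick} also determines how well Gaussian states approximate the absolute value of the energy. Let $\|h_2\|_{\mathrm{Gauss}}$ be the maximum of $|\tr(\rho h_2)|$ over Gaussian states $\rho$.

\begin{corollary}
\label{cor:gauss}
Every quartic Hamiltonian satisfies $\|h_2\|_{\mathrm{Gauss}}\ge\|h_2\|/O(\sqrt n)$.
\end{corollary}

The SYK model shows that this is optimal~\cite{HTS,HO}.

\begin{proof}
We use the noncommutative Grothendieck inequality of Pisier and Haagerup, in the real form given in Ref.~\cite{NRV}. Let $B$ be a bilinear form on real $N\times N$ matrices, and let $\beta$ be the maximum of $|B(X,Y)|$ over $\|X\|,\|Y\|\le1$. The inequality states that $|\sum_aB(X_a,Y_a)|\le O(\beta)$ whenever each of $\sum_aX_aX_a^T$, $\sum_aX_a^TX_a$, $\sum_aY_aY_a^T$, $\sum_aY_a^TY_a$ is at most $I$.

Take $B(X,Y)=\la X|W|Y\ra$. This form is symmetric and depends only on the antisymmetric parts of its arguments. The Gaussian state with covariance matrix $X$ has energy $3B(X,X)$, so polarization gives $\beta\le\frac23\|h_2\|_{\mathrm{Gauss}}$. Choosing $X_a=Y_a=A_a$ for an optimal $\Gamma=\sum_a|A_a\ra\la A_a|$ shows that $\gamma\le O(\beta)$.

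Next let $R$ be optimal in Eq.~\eqref{eq:kappa}, and let $\{X_a\}$ be an orthonormal basis of $\wedge^2$. Put $|Y_a\ra=R|X_a\ra$, so that $\kappa=\sum_aB(X_a,Y_a)$. We have $\sum_aX_aX_a^T=\frac{N-1}2I$. We also have $\sum_aY_aY_a^T=\tr_2R^2\le I$, because $\tr_2R^2=MM^T$ for the $N\times N^3$ flattening $M$ of $R$. Hence $\kappa\le O(\sqrt N\beta)$. Now apply Eq.~\eqref{eq:upper} to $h_2$ and $-h_2$.
\end{proof}

We do not know whether the analogue of Corollary~\ref{cor:gauss} holds for $\Lmax$. Another open question is whether $\theta_0$ in Lemma~\ref{lem:state} can be taken to be a constant. Since $\gamma\le O(\|h_2\|)$ by the proof above, this would give a constant-factor approximation of the operator norm of every quartic Hamiltonian.

\section{Two-local qubit Hamiltonians}
\label{sec:qubit}

Let $H$ be a traceless $2$-local Hamiltonian on $n$ qubits, and let $\Lsep(H)$ be its largest energy over product states. Lieb~\cite{Lieb} proved that $\Lsep(H)\ge\Lmax(H)/9$ when $H$ has no one-qubit terms. Ref.~\cite{BGKT} removed that restriction and asked whether the constant can be improved. The same constant appears in the recent account of Ref.~\cite{SVZ}. The Hamiltonian $-(X_1X_2+Y_1Y_2+Z_1Z_2)$ shows that $9$ cannot be replaced by anything smaller than $3$.

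\begin{theorem}
\label{thm:lieb}
Every traceless $2$-local qubit Hamiltonian satisfies $\Lsep(H)\ge\Lmax(H)/3.82$.
\end{theorem}

This is an existence statement, like Lieb's. The proof expands a top eigenvector around the product state closest to it, a device that Parekh~\cite{Parekh} uses with Gaussian states. The resulting amplitudes are rounded by Krivine's method~\cite{Krivine}, in the complex form due to Haagerup~\cite{Haagerup}.

\begin{fact}[\bf Haagerup]
\label{fact:haagerup}
Let $(\xi,\zeta)$ be a circularly symmetric complex Gaussian pair with unit variances and $\EE\,\xi\bar\zeta=b$. Then $\EE[\xi\bar\zeta/|\xi\zeta|]=\Phi(b)$, where $\Phi$ is a bijection of the closed unit disk. Its inverse has an expansion $\Phi^{-1}(u)=\sum_{k\ge0}b_k\,u|u|^{2k}$ with real $b_k$, and $\sum_k|b_k|\,\alpha^{2k+1}=1$ for a constant $\alpha$ with $1<1/\alpha<1.41$.
\end{fact}

\begin{proof}[\bf Proof of Theorem~\ref{thm:lieb}]
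By Lemma~1 of Ref.~\cite{BGKT}, we may assume that $H$ contains only weight-two Pauli operators. Let $\psi$ be a top eigenvector. Applying single-qubit unitaries, we may also assume that $|0^n\ra$ has the largest overlap with $\psi$ among all product states. Rescale $\psi$ so that $\la0^n|\psi\ra=1$. Then for all $z\in\mathbb C^n$,
\[
\Big|\sum_{y\in\{0,1\}^n}\la y|\psi\ra\prod_az_a^{y_a}\Big|^2\le\prod_a(1+|z_a|^2).
\]
Expanding to first order in $z$ shows that all amplitudes of Hamming weight one vanish. Let $|ab\ra$ be the basis state with ones at positions $a\ne b$, and set $A_{ab}=\la ab|\psi\ra$ and $A_{aa}=0$. The second order gives $\mathrm{Re}(z^TAz)\le\|z\|_2^2$. Since $A$ is complex symmetric, its Takagi factorization shows that $\|A\|\le1$. The eigenvalue equation gives
\begin{equation}
\Lmax(H)=\la0^n|H|\psi\ra=\la0^n|H|0^n\ra+\Delta,\qquad \Delta=\mathrm{Re}\sum_{a<b}\la0^n|H|ab\ra A_{ab}.
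\label{eq:overlap}
\end{equation}

Define $B_{ab}=\Phi^{-1}(\alpha A_{ab})$. This matrix is symmetric with zero diagonal. It is a linear combination of entrywise products of $A$ and $\bar A$. The operator norm is submultiplicative under such products, so $\|B\|\le\sum_k|b_k|\alpha^{2k+1}=1$. By the Takagi factorization of $B$, there is a centered complex Gaussian vector $\xi$ with $\EE\,\xi\xi^\dagger=I$ and $\EE\,\xi\xi^T=B$.

For $a\ne b$ the pair $(\xi_a,\bar\xi_b)$ is circularly symmetric, with correlation $B_{ab}$. The phases $z_a=\xi_a/|\xi_a|$ therefore satisfy $\EE\,z_az_b=\alpha A_{ab}$ by Fact~\ref{fact:haagerup}, and $\EE\,z_a\bar z_b=0$ by circular symmetry. Consider the random product state
\[
\bigotimes_{a=1}^n\frac12\big(I+z_a|1\ra\la0|+\bar z_a|0\ra\la1|\big).
\]
Its expected energy is $\alpha\Delta/2$. Hence $\Delta\le(2/\alpha)\Lsep(H)$, and Eq.~\eqref{eq:overlap} gives
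\[
\Lmax(H)\le(1+2/\alpha)\Lsep(H)\le3.82\,\Lsep(H).\qedhere
\]
\end{proof}

A lossless rounding step, with $\alpha=1$, would give exactly the constant $3$. Whether $3$ is the true constant remains open.

\appendix

\section{Energy of the non-Gaussian state}
\label{app:state}

In this appendix we prove Lemma~\ref{lem:state}. We express $E(\theta)$ through traces, bound its derivatives, and truncate its Taylor series at order $O(\log n)$. Tensors may now be complex. The following elementary fact is in the spirit of the graph-sum bounds of Ref.~\cite{MS}.

\begin{fact}
\label{fact:contract}
Suppose a tensor $U$ is obtained by contracting one or more indices of $S$ with indices of $S'$, and that each of $S$ and $S'$ retains at least one free index. Then $\tn{U}\le\tn{S}\cdot\tn{S'}$.
\end{fact}
\begin{proof}
Divide the free indices into inputs and outputs, with both groups nonempty. Some free index of $S$ and some free index of $S'$ lie in different groups, since otherwise all free indices would lie in the same group. Transposing if necessary, assume that $S$ has an input and $S'$ has an output. Let $M$ be the flattening of $S$ that maps its inputs to its outputs and the contracted indices. Let $M'$ be the flattening of $S'$ that maps the contracted indices and its inputs to its outputs. The chosen flattening of $U$ is $(I\otimes M')(M\otimes I)$, whose norm is at most $\|M\|\,\|M'\|$.
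\end{proof}

\subsection{Reduction to traces}

Let $\tau$ be the normalized trace. Write $O(\theta)=e^{i\theta K}Oe^{-i\theta K}$ and $DO=i[K,O]$. Note that $f_p(\theta)=f_p$ and $c_p=(f_p+g_p)/\sqrt2$. From $\rho_0=\rho_0\cdot if_pd_p$ we get $\rho_0f_p=-i\rho_0d_p$. By induction, for distinct indices,
\[
\rho_0f_{p_1}\cdots f_{p_j}=(-i)^j\rho_0\,d_{p_1}\cdots d_{p_j}.
\]
Moreover, $\tr(\rho_0O)=\tau(O)$ whenever $O$ is a polynomial in the operators $d$ and $g$, because every non-identity term of $\rho_0$ contains some $f_p$. Expanding $h_2$ and using the antisymmetry of $W$ gives
\begin{equation}
E(\theta)=-\frac14\sum_{j=1}^3\binom4j(-i)^j\la W,M_j(\theta)\ra,\qquad
M_j(\theta)_{p_1p_2p_3p_4}=\tau\big(d_{p_1}\cdots d_{p_j}\,g_{p_{j+1}}(\theta)\cdots g_{p_4}(\theta)\big).
\label{eq:E}
\end{equation}
The terms $j=0$ and $j=4$ are absent because a product of four distinct Majorana operators is traceless. For the same reason $E(0)=0$.

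Each term of $K$ contains exactly one $d$, so only $j=1$ contributes to $E'(0)$. For distinct indices,
\[
\tau\big(d_p\,i[K,g_qg_rg_s]\big)=-2i\,\tau(Kd_pg_qg_rg_s)=-12iR_{pqrs}.
\]
Therefore
\begin{equation}
E'(0)=12\la W,R\ra .
\label{eq:first}
\end{equation}

\subsection{Nested commutators}

Let $\chi_1,\ldots,\chi_{2N}$ list the operators $d_p$ and $g_p$. For a tensor $S$ with $m$ indices, let $\chi(S)$ be the sum of $S_{a_1\cdots a_m}\chi_{a_1}\cdots\chi_{a_m}$ over pairwise distinct indices. Antisymmetrizing $S$ does not change $\chi(S)$. We have $K=\chi(J)$, where $J$ is obtained by padding $R$ with zeros and antisymmetrizing. Thus $\tn{J}\le1$.

A quartic monomial fails to commute with another monomial exactly when they share one or three indices. Counting the positions of the shared indices gives, for antisymmetric $S$,
\begin{equation}
[K,\chi(S)]=\pm8m\,\chi(J\cdot_1S)\pm8m(m-1)(m-2)\,\chi(J\cdot_3S).
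\label{eq:comm}
\end{equation}
Here $J\cdot_rS$ denotes a contraction of $r$ indices, and the signs will not matter. The two terms have degrees $m+2$ and $m-2$.

By a \emph{family} we mean a collection of operators $O_p=\sum_m\chi(S^m_p)$, $1\le p\le N$, where $m$ runs over odd integers and each $S^m_p$ is antisymmetric. Regard $S^m$ as a tensor with $m+1$ indices, one of which is $p$, and define
\[
\mu(O)=\sum_m\sqrt{m!}\;\tn{S^m}.
\]
The families $d$ and $g$ have $\mu=1$. In both contractions of Eq.~\eqref{eq:comm}, the tensor $J$ retains a free index and $S^m$ retains the index $p$. So Fact~\ref{fact:contract} applies. Including the weights $\sqrt{m!}$, the two terms contribute factors of at most
\[
8m\sqrt{(m+1)(m+2)}\qquad\text{and}\qquad 8(m-2)\sqrt{m(m-1)},
\]
where the second occurs only for $m\ge3$. Each is at most $8(m+1)^2$. Hence
\begin{equation}
\mu(DO)\le16(m+1)^2\mu(O)\qquad\text{if $O$ has degree at most $m$.}
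\label{eq:step}
\end{equation}
The family $D^kg$ has degree at most $2k+1$, so induction gives
\begin{equation}
\mu(D^kg)\le64^k(k!)^2 .
\label{eq:growth}
\end{equation}

We also need the two-point functions
\begin{equation}
\tau(d_pd_q)=\tau(g_p(\theta)g_q(\theta))=\delta_{pq},\qquad \tau(d_p\,g_q(\theta))=0 .
\label{eq:two}
\end{equation}
The first identities follow from unitary invariance of $\tau$. For the last one, note that every monomial of $D^kg_q$ has degree $2k+1$ modulo $4$, and that the number of its factors $d$ equals $k$ modulo $2$. The monomial $d_p$ would require $k$ to be both even and odd, so it never occurs.

\subsection{Derivatives at zero}

For four families $O^1,\ldots,O^4$, suppress the indices $p_1,\ldots,p_4$ and define the tensor
\[
\tau_c(O^1,O^2,O^3,O^4)=\tau(O^1O^2O^3O^4)-\tau(O^1O^2)\tau(O^3O^4)+\tau(O^1O^3)\tau(O^2O^4)-\tau(O^1O^4)\tau(O^2O^3).
\]
We claim that if the degrees of the four families sum to at most $m$, then
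\begin{equation}
\tn{\tau_c(O^1,O^2,O^3,O^4)}\le2^m\prod_{i=1}^4\mu(O^i).
\label{eq:connected}
\end{equation}
By multilinearity we may assume that $O^i$ is homogeneous of degree $m_i$, with coefficient tensor $S^i$, and that $m=\sum_im_i$.

By Wick's theorem for $\tau$, the trace of a product of $m$ Majorana operators is a signed sum, over perfect matchings, of products of Kronecker deltas. A matching that pairs two indices of the same $S^i$ contributes zero by antisymmetry. Every other matching defines a multigraph on four vertices with odd degrees $m_i$. Such a graph is either connected or has two components with two vertices each. The disconnected graphs give exactly the three products subtracted in $\tau_c$.

For a connected graph, order the vertices so that each one after the first is adjacent to an earlier one, and contract the tensors in this order. The indices $p_i$ remain free, so Fact~\ref{fact:contract} applies at each step. The resulting tensor has norm at most $\prod_i\tn{S^i}$. The number of matchings is
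\[
(m-1)!!\le\sqrt{m!}\le2^m\prod_i\sqrt{m_i!}\,,
\]
because a multinomial coefficient with four parts is at most $4^m$. This proves Eq.~\eqref{eq:connected}.

By Eq.~\eqref{eq:two}, the difference between $M_j(\theta)$ and its connected part does not depend on $\theta$. For $k\ge1$, the derivative $M_j^{(k)}(0)$ is therefore obtained by applying the Leibniz rule to $\tau_c$. At most three factors depend on $\theta$, and the total degree after $k$ differentiations is at most $2k+4$. Eqs.~(\ref{eq:growth},\ref{eq:connected}) give
\[
\tn{M_j^{(k)}(0)}\le\sum_{k_1+k_2+k_3=k}\frac{k!}{k_1!\,k_2!\,k_3!}\;2^{2k+4}\,64^k\,(k_1!\,k_2!\,k_3!)^2\le16\,C^k(k!)^2,\qquad C=768 .
\]
Here we used that there are at most $3^k$ terms and that $k_1!\,k_2!\,k_3!\le k!$.

Any complex tensor $M$ with four indices satisfies $|\la W,M\ra|\le\kappa\tn{M}$. Indeed, multiplying by a phase, taking the real part, and antisymmetrizing do not increase $\tn{M}$. The coefficients in Eq.~\eqref{eq:E} have total absolute value $7/2$, so
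\begin{equation}
|E^{(k)}(0)|\le56\,\kappa\,C^k(k!)^2 .
\label{eq:atzero}
\end{equation}

\subsection{The Taylor remainder}

For the remainder a cruder estimate suffices. Let $O$ be a product of at most three distinct operators $g_p$, and let $\|O\|_\tau=\tau(O^\dagger O)^{1/2}$. For antisymmetric $S$ we have $\|\chi(S)\|_\tau=\sqrt{m!}\,\|S\|_2$, and $\|J\cdot_rS\|_2\le\|S\|_2$ for $r=1,3$. The computation leading to Eq.~\eqref{eq:step} thus applies to a single operator of any degree, with $\|S\|_2$ in place of $\tn{S}$. Since $D^iO$ has degree at most $2i+3$,
\[
\|D^kO\|_\tau\le\prod_{i=0}^{k-1}16(2i+4)^2=64^k((k+1)!)^2\le C^k(k!)^2 .
\]
An entry of $M_j^{(k)}(\theta)$ with distinct indices is the normalized trace of a unitary times $(D^kO)(\theta)$. Its absolute value is therefore at most $\|D^kO\|_\tau$. Since $\sum|W_{pqrs}|\le N^2\|W\|_2\le N^2\kappa$, we get, for every real $\theta$,
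\begin{equation}
|E^{(k)}(\theta)|\le56\,N^2\kappa\,C^k(k!)^2 .
\label{eq:anytheta}
\end{equation}

Now set
\[
\ell=2+\lceil2\log_2N\rceil,\qquad \theta_0=\frac1{336\,C^2\ell},\qquad a_k=k!\,(C\theta)^k .
\]
Then $N^2\le2^{\ell-2}$, and for $0\le\theta\le\theta_0$ we have $a_{k+1}\le a_k/2$ whenever $k<\ell$. Let $r_k$ be the difference between $E(\theta)$ and its Taylor polynomial of degree $k-1$. If $2\le k\le\ell$, we expand up to order $\ell$, using Eq.~\eqref{eq:atzero} for the coefficients and Eq.~\eqref{eq:anytheta} for the Lagrange remainder. This gives
\begin{equation}
|r_k|\le56\kappa\Big(\sum_{i=k}^{\ell-1}a_i+N^2a_\ell\Big)\le56\,\kappa\,(2+2^{k-2})\,k!\,(C\theta)^k .
\label{eq:taylor}
\end{equation}
If $k>\ell$, the same final bound follows directly from Eq.~\eqref{eq:anytheta}, since $N^2\le2^{k-2}$.

For $k=2$ we get $|r_2|\le336\,C^2\kappa\theta^2\le\kappa\theta$. Together with Eq.~\eqref{eq:first} this is Eq.~\eqref{eq:linear}. For general $k$, Eq.~\eqref{eq:taylor} is the claimed truncation bound. Finally, $D^kO$ contains $N^{O(k)}$ monomials, so $E^{(k)}(0)$ can be computed from Eq.~\eqref{eq:E} in time $N^{O(k)}$. This proves Lemma~\ref{lem:state}. \qed

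\section{Rounding to a Gaussian state}
\label{app:gauss}

In this appendix we prove Lemma~\ref{lem:gauss}. Write an optimal solution of Eq.~\eqref{eq:gamma} as $\Gamma=\sum_a|A_a\ra\la A_a|$ with pairwise orthogonal $A_a\in\wedge^2$. Let $Y=\sum_a\varepsilon_aA_a$ with independent uniform signs $\varepsilon_a$. Then
\[
\EE\,3\la Y|W|Y\ra=\gamma,\qquad |3\la Y|W|Y\ra|\le3\|W\|_2\,\tr\,\Gamma\le3N\kappa .
\]
We use the matrix Rademacher bound of Ref.~\cite{Tropp}. For hermitian $N\times N$ matrices $H_a$ with $\sum_aH_a^2\le I$, it states that
\[
\Pr\Big[\Lmax\Big(\sum_a\varepsilon_aH_a\Big)\ge s\Big]\le Ne^{-s^2/2}.
\]
Apply it to $H_a=iA_a$ with $s^2=2\ln(6N^2)$. The spectrum of $iY$ is symmetric, so $\Pr[\|Y\|>s]\le1/(6N)$.

Set $X=Y/s$ if $\|Y\|\le s$, and $X=0$ otherwise. The Gaussian state with covariance matrix $X$ has energy $3\la X|W|X\ra$. The expected value of this energy is at least
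\[
\frac{\gamma-\kappa/2}{s^2}\ge\frac{\gamma}{2s^2}.
\]
The energy never exceeds $\gamma$, because $|X\ra\la X|$ is feasible in Eq.~\eqref{eq:gamma}. Hence it is at least $\gamma/(4s^2)$ with probability at least $1/(4s^2)$. The best of $\lceil8s^2\rceil$ independent samples reaches this value with probability at least $1-e^{-2}>2/3$. \qed

\section{Removing the quadratic term}
\label{app:reversal}

In this appendix we prove Lemma~\ref{lem:reversal}. The identity $\Lmax(h')=\Lmax(h)$ is Lemma~6 of Ref.~\cite{BGKT}. As in that work, let $\Theta$ be complex conjugation in the standard basis followed by the Pauli operator $c_1c_3\cdots c_{N+1}$. This antiunitary map satisfies $\Theta c_p\Theta^{-1}=(-1)^nc_p$ for all $p$. Consequently it preserves $h'$ and changes the sign of $h'Z$.

Let $\sigma=\frac12(\rho'+\Theta\rho'\Theta^{-1})$. Then $\tr(\sigma h')=\tr(\rho'h')$ and $\tr(\sigma h'Z)=0$. A circuit for $\Theta\rho'\Theta^{-1}$ is obtained by complex conjugating each gate of the circuit for $\rho'$ and appending the Pauli operator above. So $\sigma$ can be prepared with one additional random bit.

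To prepare $\rho$, measure $Z$ in the state $\sigma$. If the outcome is $+1$, keep the first $n$ modes. Otherwise output the maximally mixed state, which has energy zero. Since $h(I+Z)=h'(I+Z)$,
\[
\tr(\rho h)=\tfrac12\tr\big(\sigma h'(I+Z)\big)=\tfrac12\tr(\rho'h').
\]
This proves Lemma~\ref{lem:reversal}. \qed

\end{document}
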